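# Stalling Byzantine Agreement: Noisy Coins as Bait

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that randomized Byzantine agreement among $n$ players, up to $t<n/3$ of whom can be corrupted, takes $\Theta(1+t^2/n)$ synchronous rounds in expectation. The adversary has full information and may corrupt a player after seeing its current coins. The best earlier lower bound we know of, from 1998, is $\Omega(t/\sqrt{n\log n})$. When $t$ is proportional to $n$, randomization therefore saves only a constant factor over the $t+1$ rounds of a deterministic protocol. Our adversary releases a noisy copy of the players' coins. The noise barely changes a typical player's record, so it requires few corruptions. Yet it keeps steering the protocol onto baits: outcomes so close that one liar can split the other players.

## 1 Introduction

Since the early 1980s, randomization has been the main tool for speeding up *Byzantine agreement*, the task of getting $n$ players to settle on one bit when up to $t$ of them lie. Randomization works very well if communication is private, or if the liars are chosen in advance. Its value has remained unknown when the adversary sees everything and chooses whom to corrupt as the protocol runs. For $t$ proportional to $n$, the known lower bound was about $\sqrt n$ rounds and the known upper bound about $n$.

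In this paper we close the gap for every $t<n/3$, up to a constant factor. The main step is a lower bound, which we obtain by letting the adversary add noise to the players' coins.

### 1.1 Byzantine Agreement

Deterministic protocols need $t+1$ rounds, and this many suffice (Pease, Shostak, and Lamport, 1980; Fischer and Lynch, 1982). Ben-Or (1983) and Rabin (1983) introduced randomized protocols.

Against an adaptive adversary with full information, Bar-Joseph and Ben-Or (1998) proved a lower bound of $\Omega(t/\sqrt{n\log n})$ rounds. Their adversary only crashes players, and for crashes their bound is tight when $t$ is proportional to $n$. Nearly the same speed is attainable when faulty players can drop messages (Hajiaghayi, Kowalski, and Olkowski, 2024). For players who can lie, Dufoulon and Pandurangan (2025) gave a protocol that takes $O((1+t^2/n)\log n)$ rounds. It was left open whether the right order is $t/\sqrt n$, $t^2/n$, or something in between.

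### 1.2 Dissemination Noise

Our use of noise has a parallel in Echenique and He (2024). They study a data owner who publishes a perturbed copy of a dataset. A slight perturbation hardly matters to a researcher who examines a few variables. For one who combs through very many, it creates *baits*, patterns that appear in the published data and not in the raw data. When the dataset is released repeatedly, they track a posterior probability that is updated after each release and acts as a depletable stock.

In this analogy, the data owner is the adversary. The raw data are the coins, with one row for each player, and altering a row requires corrupting that player. The protocol combs through all the rows and falls for the baits. The stock is the posterior probability that a row has never been altered. Their noise, however, is independent across entries, while ours is steered toward a target.

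### 1.3 Setup and Key Results

Proposition 1 shows that every protocol needs $\Omega(t^2/n)$ rounds, even to succeed with probability $1/2$. Proposition 2 gives a protocol that never errs and takes $O(1+t^2/n)$ rounds in expectation.

For intuition, suppose that each round takes a majority vote of $n$ fresh coins. The adversary can stall the protocol by producing a near tie, which requires changing about $\sqrt n$ coins. Corrupting new players for this purpose in every round exhausts the budget after $t/\sqrt n$ rounds. Reusing the same players carelessly allows the protocol to identify them and ignore them.

The adversary does better by spreading the noise over everyone. Each coin is then biased by about $1/\sqrt n$. Over $R$ rounds, these biases move a player's whole record only about $\sqrt{R/n}$ in total variation. So about $\sqrt{nR}$ corruptions should suffice, which allows $R\approx t^2/n$. We prove that this accounting holds for every protocol.

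### 1.4 Alternative Adversaries

The power of the adversary matters. With private channels, a constant expected number of rounds suffices (Feldman and Micali, 1997). If the corrupted players are chosen in advance and $t/n$ is bounded away from $1/3$, then $O(\log n)$ rounds suffice (Goldwasser, Pavlov, and Vaikuntanathan, 2006).

Timing also matters. Our adversary, like that of Bar-Joseph and Ben-Or, can corrupt a player after seeing its coin and before its messages are delivered. If corruptions must precede the coins, the resilient functions of Ajtai and Linial (1993) supply a shared coin, and hence constant expected time, for $t$ up to a small multiple of $n/\log^2 n$.

This distinction explains the $O(t/\log n)$ bound of Chor and Coan (1985), which also appears in Dufoulon and Pandurangan (2025). It lies below our lower bound when $t\gg n/\log n$. That bound relies on small committees whose honest members' coins are final once tossed. Under our timing, a committee of $k$ players can typically be split by $O(\sqrt k)$ corruptions made after the toss. Proposition 1 shows that no protocol attains $O(t/\log n)$ in that range under our timing.

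### 1.5 Related Literature

Our argument keeps both decisions possible, in the tradition of Fischer, Lynch, and Paterson (1985). Aspnes (1998), Bar-Joseph and Ben-Or (1998), and Attiya and Censor (2008) developed probabilistic versions of this method for crash faults. King and Saia (2016) and Huang, Pettie, and Zhu (2024) design asynchronous protocols that identify players who bias their coins. Our result limits how quickly such screening can produce agreement.

We also build on the study of collective coin flipping, begun by Ben-Or and Linial (1985). Kalai, Komargodski, and Raz (2018) and Etesami, Mahloujifar, and Mahmoody (2020) give adaptive attacks when each player speaks once. The closest work is Haitner and Karidi-Heller (2020), who bias protocols in which players speak many times using $\tilde O(\sqrt n)$ corruptions. They choose the corrupted players at random and spread small biases over their messages. Lemma 3 follows this plan, and can be viewed as a many-turn version of a coupling of Marton (1996). Lemma 1 uses the equilibrium measure of classical potential theory.

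## 2 Model and Optimal Stalling Using Noise

### 2.1 The Baseline Model

#### 2.1.1 Players and Their Coins

There are $n\ge4$ players, each with an input bit. Every pair is joined by an authenticated channel. In round $r$, player $i$ draws a *coin* from a finite set, according to a fixed distribution $p_{r,i}$ with full support. Coins are independent across players and rounds.

A player's state and coin determine the messages it sends. Its state, its coin, and the messages it receives determine its next state. At the end of a round, a player may irrevocably *decide* a bit, which its state then records.

#### 2.1.2 The Adversary

The adversary knows the protocol and may corrupt a total of $t$ players, where $1\le t<n/3$. In each round it sees all states and all current coins. It may then corrupt more players, and it chooses that round's messages for all corrupted players. A player who is never corrupted is *honest*.

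A protocol *succeeds within $R$ rounds* if all honest players have decided the same bit by the end of round $R$, and this bit equals their common input whenever they have one.

#### 2.1.3 Remarks about the Model

First, there is no bound on message length, on computation, or on the size of the finite coin sets. The adversary's computation is also unrestricted.

Second, the lower bound uses the requirement about common inputs only in executions with no corruptions.

Third, the lower bound allows protocols that sometimes decide incorrectly or never decide.

### 2.2 Stalling Using Noise

We first put a price on perturbing one round of coins. We then show that a constant price per round keeps both decisions open. Finally, we convert prices into corruptions. All proofs are in the Appendix.

#### 2.2.1 The Price of a Bait

Let $p$ be the product distribution of one round's coins, on the set $X=\prod_i X_i$. For a distribution $q$ on $X$ and a set $J$ of players, let $q_J$ be the marginal on $J$. Write $D$ for Kullback–Leibler divergence, in natural logarithms. Let $a_j(q)$ be the average of $D(q_J\Vert p_J)$ over all sets $J$ of size $j$. Define the *price* of $q$ by

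$$
C(q)=\sum_{j=1}^n (w_j-w_{j+1})\,a_j(q),\qquad\text{where } w_j=\sqrt{\frac{n+1-j}{n}} .
$$

The coefficients are nonnegative and sum to one, so $0\le C(q)\le D(q\Vert p)$.

Two coin vectors are *neighbors* if they differ in exactly one player's coin. For $A\subseteq X$, the *boundary* $\partial A$ is the set of vectors that have a neighbor on the other side of the partition $\{A,X\setminus A\}$. Boundary points are our baits, because at such a point one player is pivotal.

**Lemma 1.** *Suppose $\alpha=\min\{p(A),1-p(A)\}>0$. Then some distribution $q$ supported on $\partial A$ satisfies $C(q)\le\ln(1/\alpha)+4$.*

The bound does not grow with $n$. This would be false for the divergence itself, since a near tie among $n$ fair coins has probability of order $1/\sqrt n$. But a near tie is hard to detect from half of the coins, and the price puts most of its weight on such partial views.

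#### 2.2.2 Keeping Both Decisions Open

Fix a protocol and a horizon $R$. We define finite sets of *legal* states and messages recursively. At time $0$, a player's legal states are its two input states. A round-$r$ message from $i$ to $j$ is legal if $i$ sends it to $j$ from some legal state with some coin. A state at time $r$ is legal if it results from a legal state, a coin, and legal messages. A *configuration* lists one legal state for each player.

Take a configuration $s$ at time $r-1$, a coin vector $x$, and a set $F$ of players. Let $\operatorname{Out}(s,x,F)$ be the set of configurations at time $r$ that can arise as follows. Players outside $F$ follow the protocol. Players in $F$ send arbitrary legal messages and take arbitrary legal states.

For a configuration $s$ at time $R$, let $N_b(s)$ count the players that have decided $b\in\{0,1\}$, and set

$$
U_b(s)=\exp\big(-(N_{1-b}(s)-n/2)_+\big).
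$$

For earlier times, define recursively

$$
G_b(s,x)=\max\big\{e^{-|F|}\,U_b(s') : F\subseteq\{1,\dots,n\},\ s'\in\operatorname{Out}(s,x,F)\big\},
\qquad
U_b(s)=\mathbb E_{x\sim p}\,G_b(s,x).
$$

Thus $U_b$ measures how easily the adversary can block the decision $1-b$ without altering the distribution of the coins. Finally, let

$$
V(s)=-\ln\min\{U_0(s),U_1(s)\}\ \ge 0 .
$$

A small value of $V$ means that either decision can be blocked. At time $R$, we have $V(s)=(\max\{N_0(s),N_1(s)\}-n/2)_+$.

**Lemma 2.**

*(i) Suppose that on both unanimous input vectors, with no corruptions, the protocol succeeds within $R$ rounds with probability at least $\varepsilon>0$. Then some input configuration $s_0$ has $V(s_0)\le\ln(2e/\varepsilon)$.*

*(ii) Let $s$ be a configuration at a time before $R$. There is a distribution $q$ for the next round's coins, and for each $x$ a set $F(x)$ and a configuration $s'(x)\in\operatorname{Out}(s,x,F(x))$, such that*

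$$
C(q)+\mathbb E_{x\sim q}\big[\,|F(x)|+V(s'(x))\,\big]\le V(s)+9 .
$$

#### 2.2.3 Reusing Corrupted Players

Consider a process with a fixed finite number of steps, each of which publishes one value. At each step, the published record determines three things: an *owner* among the $n$ players, a *raw* distribution $\mu$ with full support on a finite set, and a *target* distribution $\nu$ on that set.

The owner makes a fresh draw from $\mu$. The adversary sees it and may mark the owner as *touched*, permanently. An untouched owner's draw is published unchanged. For a touched owner, the adversary chooses what to publish.

Let $\kappa_i$ be the expected sum of $D(\nu\Vert\mu)$ over the steps owned by player $i$, when every published value follows its target distribution.

**Lemma 3.** *The adversary has a randomized strategy under which every published value follows its target distribution, conditional on the earlier record, and each player $i$ is touched with probability at most $\sqrt{2\kappa_i}$.*

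The square root is taken once, after summing over all of a player's steps. This is the gain from reuse. As long as the record leaves doubt about whether a player has been touched, that doubt can absorb further noise.

#### 2.2.4 The Lower Bound

**Proposition 1.** *Suppose a protocol succeeds within $R$ rounds with probability at least $\varepsilon>0$, for every input vector and every adversary. Then*

$$
9R+\ln(2e/\varepsilon)\ \ge\ \frac{\varepsilon^2t^2}{16\,n}.
$$

For example, success with probability $1/2$ requires $R\ge t^2/(576n)-1$. By Markov's inequality, a protocol that never errs needs $\Omega(1+t^2/n)$ rounds in expectation. We have not optimized the constants.

## 3 An Optimal Protocol

The lower bound is attained by rotating a shared coin through about $t^2/n$ committees. The protocol follows Chor and Coan (1985) and Dufoulon and Pandurangan (2025). Only the choice of parameters and the analysis in expectation are ours.

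**Proposition 2.** *There is a protocol in which honest players never decide differently, never decide against a common input, and all decide within $O(1+t^2/n)$ rounds in expectation, against every adversary.*

Together, Propositions 1 and 2 show that the optimal expected number of rounds is $\Theta(1+t^2/n)$.

### 3.1 Further Extensions

#### 3.1.1 Collective Coin Flipping

Consider a protocol of bounded length in which the public transcript determines who speaks next and the distribution of the message, on a finite set. Players may speak many times. The adversary may corrupt a speaker after seeing its message and replace that message.

**Proposition 3.** *Any set of transcripts that has probability $\beta>0$ under honest play can be forced with certainty, using at most $\sqrt{2n\ln(1/\beta)}$ corruptions in expectation.*

For this adversary, the proposition removes the logarithmic factors from the bound of Haitner and Karidi-Heller (2020) and covers arbitrarily unlikely outcomes. Their main theorem also handles an adversary who must corrupt a speaker before seeing its message, which ours does not.

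#### 3.1.2 Asynchronous Networks

Delivering all messages in lockstep is one possible asynchronous schedule. So Proposition 1 also bounds the number of rounds of asynchronous protocols that toss boundedly many coins per step, against the same adversary.

## 4 Concluding Discussion

A protocol can try to screen out players who bias their coins, but an adversary who hides the bias as thinly spread noise can stall it for order $t^2/n$ rounds. No adversary can stall every protocol for longer. Our analysis does not cover adversaries who must corrupt players before their coins are drawn, or who are limited to efficient computation.

## A Proofs

### A.1 Proof of Lemma 1

Norms, inner products, and variances are taken under $p$. We use the standard orthogonal decomposition on a product space (O'Donnell, 2014, Chapter 8). Every $f:X\to\mathbb R$ is an orthogonal sum $f=\sum_S f_S$ over sets $S$ of players, with $\mathbb E[f\mid x_J]=\sum_{S\subseteq J}f_S$. If $x^{(i)}$ denotes $x$ with coordinate $i$ redrawn, then

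$$
I(f):=\frac12\sum_i\mathbb E\big(f(x)-f(x^{(i)})\big)^2=\sum_S|S|\,\|f_S\|^2\ \ge\ \operatorname{Var}(f).
$$

*Step 1: choosing $q$.* The boundary is nonempty because $\alpha>0$. Among probability densities $f$ with respect to $p$ that vanish outside $\partial A$, choose one that minimizes

$$
\mathcal E(f)=\sum_S\frac{\|f_S\|^2}{1+|S|}.
$$

A minimizer exists by compactness. Let $q=fp$, $\mathcal E=\mathcal E(f)\ge1$, and $u=\sum_S f_S/(1+|S|)$.

For $x\in\partial A$, move $f$ toward the density of the point mass at $x$. The derivative of the objective in this direction is $2(u(x)-\mathcal E)$, which must be nonnegative. Hence $v=u/\mathcal E$ is at least $1$ on $\partial A$. Moreover,

$$
\|v\|^2+I(v)=\sum_S(1+|S|)\|v_S\|^2=1/\mathcal E .
$$

*Step 2: bounding $\mathcal E$.* Let $z=\min\{1,|v|\}$. Then $z=1$ on $\partial A$, and $\|z\|^2+I(z)\le1/\mathcal E$. Put $g=(1-z)\mathbf 1_A$.

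Consider two neighbors. If both lie in $A$, then $g$ and $z$ change by the same absolute amount between them. If both lie outside $A$, then $g$ vanishes at both. If they lie on opposite sides, both belong to $\partial A$, and again $g$ vanishes at both. Therefore $I(g)\le I(z)$.

Since $\mathbf 1_A=g+z\mathbf 1_A$,

$$
\sqrt{\operatorname{Var}(\mathbf 1_A)}\le\sqrt{\operatorname{Var}(g)}+\|z\|\le\sqrt{I(z)}+\|z\|\le\sqrt{2/\mathcal E}.
$$

As $\operatorname{Var}(\mathbf 1_A)\ge\alpha/2$, we get $\mathcal E\le4/\alpha$.

*Step 3: bounding the price.* The density of $q_J$ with respect to $p_J$ is $\mathbb E[f\mid x_J]$. By Jensen's inequality, $D(q_J\Vert p_J)\le\ln\sum_{S\subseteq J}\|f_S\|^2$. Averaging over sets $J$ of size $j$ and applying Jensen's inequality again gives

$$
a_j(q)\le\ln e_j,\qquad\text{where } e_j=\sum_S\|f_S\|^2\,\frac{\binom j{|S|}}{\binom n{|S|}} .
$$

The identity $\sum_{j=0}^n\binom jk=\binom{n+1}{k+1}$ shows that $\sum_{j=0}^n e_j=(n+1)\mathcal E$. The $e_j$ are nonnegative and nondecreasing, and $n\ge4$, so

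$$
e_j\le\frac{(n+1)\,\mathcal E}{n+1-j}=\frac{n+1}{n}\cdot\frac{\mathcal E}{w_j^2}\le\frac{5}{\alpha\,w_j^2}.
$$

It follows that

$$
C(q)\le\ln\frac5\alpha+2\sum_{j=1}^n(w_j-w_{j+1})\ln\frac1{w_j}\le\ln\frac5\alpha+2\int_0^1\ln\frac1w\,dw\le\ln\frac1\alpha+4.\qquad\blacksquare
$$

### A.2 Proof of Lemma 2

We begin with two properties of $\operatorname{Out}$.

First, $\operatorname{Out}(s,x,F)$ is a product over players of sets of states, because players in $F$ choose their messages to different receivers separately. It contains the configuration $\operatorname{next}(s,x)$ that results when everyone follows the protocol.

Second, suppose $(s,x)$ and $(\tilde s,\tilde x)$ differ only in the state and coin of player $i$. Then $\operatorname{Out}(\tilde s,\tilde x,F)\subseteq\operatorname{Out}(s,x,F\cup\{i\})$, and so

$$
G_b(s,x)\ge G_b(\tilde s,\tilde x)/e. \tag{1}
$$

Consequently, whenever $s$ and $\tilde s$ differ in one player's state,

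$$
U_b(s)\ge U_b(\tilde s)/e. \tag{2}
$$

At time $R$, inequality (2) follows directly from the definition.

All values of $U_b$ and $G_b$ lie in $(0,1]$. At time $R$, one of $N_0,N_1$ is at most $n/2$, so $U_0+U_1\ge1$. Since $G_b(s,x)\ge U_b(\operatorname{next}(s,x))$, backward induction gives, at all times,

$$
G_0+G_1\ge1\qquad\text{and}\qquad U_0+U_1\ge1. \tag{3}
$$

Write $M=\min\{U_0,U_1\}=e^{-V}$.

**Claim.** *Suppose a product set of configurations contains $s^\circ$ and $s^*$, and $U_b(s^\circ)\ge1/2$. Then it contains some $s'$ with $M(s')\ge U_{1-b}(s^*)/(2e)$.*

If $U_b(s^*)\ge1/2$, take $s'=s^*$. Otherwise, pass from $s^\circ$ to $s^*$ by changing one player's state at a time. Let $s'$ be the last configuration on this path with $U_b\ge1/2$. The next one has $U_{1-b}>1/2$ by (3), so $U_{1-b}(s')\ge1/(2e)$ by (2). Thus $M(s')\ge1/(2e)$, which proves the claim.

*Part (i).* Let $s^b$ be the input configuration in which every input is $b$. Taking $F=\varnothing$ in every round shows that $U_b(s^b)\ge\varepsilon$. The input configurations form a product set. Choose any $s^\circ$ in it, and use (3) to choose $b$ with $U_b(s^\circ)\ge1/2$. The claim, with $s^*=s^{1-b}$, gives $s_0$ with $M(s_0)\ge\varepsilon/(2e)$.

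*Part (ii).* Fix $s$. Write $G_b(x)$ for $G_b(s,x)$, and let $H(x)=\min\{G_0(x),G_1(x)\}$.

We first choose $F(x)$ and $s'(x)$. Let $s^\circ=\operatorname{next}(s,x)$ and choose $b$ with $U_b(s^\circ)\ge1/2$. Let the pair $(F(x),s^*)$ attain the maximum that defines $G_{1-b}(x)$. The claim, applied to $\operatorname{Out}(s,x,F(x))$, gives $s'(x)$ with

$$
e^{-|F(x)|}M(s'(x))\ge\frac{G_{1-b}(x)}{2e}\ge\frac{H(x)}{2e}.
$$

Equivalently,

$$
|F(x)|+V(s'(x))\le\ln\frac1{H(x)}+\ln(2e). \tag{4}
$$

We next choose $q$. Let $A=\{x:G_0(x)>G_1(x)\}$ and $\alpha=\min\{p(A),1-p(A)\}$. Outside $A$ we have $G_0=H$, and on $A$ we have $G_1=H$. Hence

$$
U_0(s)\le p(A)+\mathbb E_pH,\qquad U_1(s)\le1-p(A)+\mathbb E_pH .
$$

So $M(s)\le\alpha+\mathbb E_pH$, and one of two cases applies.

*Case 1: $\mathbb E_pH\ge M(s)/2$.* Let $q=Hp/\mathbb E_pH$. Then

$$
C(q)+\mathbb E_q\ln\frac1H\le D(q\Vert p)+\mathbb E_q\ln\frac1H=\ln\frac1{\mathbb E_pH}\le V(s)+\ln2 .
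$$

*Case 2: $\alpha\ge M(s)/2$.* Let $q$ be the distribution given by Lemma 1. By (3), $G_0\ge1/2$ on $A$ and $G_1\ge1/2$ outside $A$. By (1), it follows that $H\ge1/(2e)$ on $\partial A$. Therefore

$$
C(q)+\mathbb E_q\ln\frac1H\le V(s)+\ln2+4+\ln(2e).
$$

In either case, combining with (4) proves the lemma, since $\ln2+4+2\ln(2e)<9$. $\blacksquare$

### A.3 Proof of Lemma 3

The adversary keeps a number $h_i\in(0,1]$ for each player. It starts at $1$ and depends only on the published record. At a step with owner $i$, write $h=h_i$ and $\rho(y)=\nu(y)/\mu(y)$. The adversary proceeds as follows.

1. If $i$ is untouched and draws $y$, publish $y$ with probability $\min\{1,\rho(y)/h\}$. Otherwise mark $i$ as touched.
2. If $i$ is touched, whether earlier or just now, publish a value $y$ drawn with probability proportional to $\mu(y)(\rho(y)-h)_+$.
3. With $y$ the published value, replace $h_i$ by $\min\{1,h/\rho(y)\}$.

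We prove by induction that the record follows the targets and that, conditional on the record, players are untouched independently with probabilities $h_i$.

Condition on the record before a step. The probability that $i$ is untouched after the step and $y$ is published equals

$$
h\,\mu(y)\min\{1,\rho(y)/h\}=\mu(y)\min\{h,\rho(y)\}.
$$

Since $\sum_y\mu(y)\rho(y)=1$, the probability that $i$ is touched after the step equals $\sum_y\mu(y)(\rho(y)-h)_+$. In particular, the distribution in item 2 is well defined whenever it is needed. The probability that $i$ is touched and $y$ is published is then $\mu(y)(\rho(y)-h)_+$.

Adding the two cases shows that $y$ is published with probability $\mu(y)\rho(y)=\nu(y)$. Given $y$, player $i$ is untouched with probability $\min\{1,h/\rho(y)\}$. The step uses only $i$'s status and fresh randomness, so the other players' statuses remain independent with unchanged probabilities. This completes the induction.

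Now let $\phi(h)=h-1-\ln h$ for $h>0$. This function is nonnegative and $\phi(1)=0$, so $\phi(\min\{1,z\})\le\phi(z)$. Conditional on the earlier record, the expected value of $\phi(h_i)$ after a step owned by $i$ is therefore at most

$$
\mathbb E_{y\sim\nu}\,\phi\!\left(\frac h{\rho(y)}\right)
=h\sum_{y:\,\nu(y)>0}\mu(y)-1-\ln h+D(\nu\Vert\mu)
\le\phi(h)+D(\nu\Vert\mu).
$$

Other steps leave $h_i$ unchanged. Hence the final value satisfies $\mathbb E\,\phi(h_i)\le\kappa_i$. Since $\phi(h)\ge(1-h)^2/2$ on $(0,1]$,

$$
\mathbb P[i\text{ is touched}]=\mathbb E[1-h_i]\le\sqrt{\mathbb E(1-h_i)^2}\le\sqrt{2\kappa_i}.\qquad\blacksquare
$$

### A.4 Proof of Proposition 1

Let $K=9R+\ln(2e/\varepsilon)$.

*Step 1: the target execution.* Start from the input configuration $s_0$ of Lemma 2(i). For each configuration, fix the objects supplied by Lemma 2(ii). In round $r$, let $q^r$ be the distribution supplied for $s_{r-1}$. Draw $x^r\sim q^r$, and set $F_r=F(x^r)$ and $s_r=s'(x^r)$. Summing the inequality of Lemma 2(ii) over rounds gives

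$$
\mathbb E\Big[\sum_{r=1}^RC(q^r)+\sum_{r=1}^R|F_r|+V(s_R)\Big]\le K. \tag{5}
$$

All terms on the left are nonnegative.

*Step 2: releasing the coins.* Choose a uniformly random ordering $\pi$ of the players, once for the whole execution. Let $J_j$ be the set of the first $j$ players. Apply Lemma 3 to the $nR$ steps $(r,j)$, in lexicographic order. The owner of step $(r,j)$ is $\pi(j)$, and its raw draw is that player's coin in round $r$. Its target is the conditional distribution of that coordinate under $q^r$, given the published coordinates in $J_{j-1}$.

The published coins then have the distribution described in Step 1, whatever $\pi$ is. In particular, they are independent of $\pi$. Write $p^r=\prod_ip_{r,i}$. For fixed $\pi$, the chain rule for divergence gives

$$
\kappa_{\pi(j)}=\sum_{r=1}^R\mathbb E\Big[D\big(q^r_{J_j}\,\Vert\,p^r_{J_j}\big)-D\big(q^r_{J_{j-1}}\,\Vert\,p^r_{J_{j-1}}\big)\Big].
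$$

Each $J_j$ is a uniformly random set of size $j$. Averaging over $\pi$ and summing by parts, with $a_0=0$ and $w_{n+1}=0$, yields

$$
\mathbb E_\pi\sum_{j=1}^nw_j\,\kappa_{\pi(j)}=\sum_{r=1}^R\mathbb E\,C(q^r)\le K .
$$

Also $\sum_{j=1}^n1/w_j=\sqrt n\sum_{k=1}^nk^{-1/2}\le2n$. Let $T$ be the number of touched players. By Lemma 3 and the Cauchy–Schwarz and Jensen inequalities,

$$
\mathbb E\,T\le\mathbb E_\pi\sum_j\sqrt{2\kappa_{\pi(j)}}\le\mathbb E_\pi\sqrt{4n\sum_jw_j\kappa_{\pi(j)}}\le2\sqrt{nK}. \tag{6}
$$

*Step 3: the adversary.* In round $r$, the adversary sees the raw coins and computes the published vector $x^r$ as in Step 2. It corrupts every newly touched player and every player in $F_r$.

A corrupted player outside $F_r$ sends the messages that the protocol prescribes for its state in $s_{r-1}$ and its coin in $x^r$. Players in $F_r$ send legal messages that witness $s_r\in\operatorname{Out}(s_{r-1},x^r,F_r)$. If this plan would require more than $t$ corruptions, the adversary abandons it.

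An uncorrupted player's published coin is its raw coin. So, by induction on $r$, as long as the plan is followed, every uncorrupted player's actual state is its state in $s_r$.

*Step 4: the protocol fails.* Let

$$
Z=T+\sum_r|F_r|+2V(s_R).
$$

Suppose $Z\le t$. Then the plan is completed within the budget, and $V(s_R)\le t/2$. Since $t<n/3$,

$$
\max\{N_0(s_R),N_1(s_R)\}\le\frac n2+\frac t2<n-t .
$$

There are at least $n-t$ honest players, so they have not all decided the same bit.

Success therefore requires $Z>t$. By (5), (6), and Markov's inequality,

$$
\varepsilon\le\frac{2\sqrt{nK}+2K}{t}.
$$

If $K\le n$, this gives $\varepsilon t\le4\sqrt{nK}$, which is the desired bound. If $K>n$, the bound holds trivially. $\blacksquare$

### A.5 Proof of Proposition 2

Let $m=\lceil2^{15}t^2/n\rceil$. If $m>n$, then $t>n/182$, so $t+1=O(1+t^2/n)$. In that case we use the deterministic protocol of Pease, Shostak, and Lamport (1980), which succeeds within $t+1$ rounds for every $t<n/3$.

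Otherwise, fix $m$ disjoint committees, each of size $k=\lfloor n/m\rfloor\ge n/(2m)$. Represent bits as $\pm1$. Each player holds a bit $v$, initially its input. The protocol runs in phases of three rounds and assigns committees to phases cyclically. All messages are sent to every player, including the sender.

1. **Vote.** Send $v$. A player who receives the same bit from at least $n-t$ players *proposes* that bit.
2. **Lock.** Send the proposal, if any. A player who receives at least $t+1$ proposals for a bit *locks*, setting $v$ to that bit. If it receives at least $n-t$, it also decides that bit.
3. **Toss.** Each member of the current committee sends a fair $\pm1$ coin. A player who did not lock in this phase sets $v$ to the sign of the sum received from the committee. Missing or invalid values, and ties, count as $+1$.

Players keep participating after they decide.

*Correctness.* Fix a phase, and let $W$ be the set of players not corrupted by the end of its second round. Two sets of $n-t$ players share at least $t+1$ members, one of whom is in $W$. So members of $W$ cannot propose different bits. Any $t+1$ proposals include one from $W$. Hence all members of $W$ who lock do so on the same bit, which we call $b$. If none locks, put $b=+1$.

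If an honest player decides, at least $n-2t\ge t+1$ of the proposals it received came from $W$. Then every honest player locks on that bit. If all honest players begin a phase with the same bit, they all propose it, lock on it, and decide it. These facts imply that honest players never decide differently and never decide against a common input.

*Running time.* Let $S$ be the sum of the raw coins of the current committee, including those of corrupted members. Call the phase *lucky* if $bS\ge\sqrt k/2$. The bit $b$ is determined before these coins are drawn. Since $\mathbb ES^2=k$ and $\mathbb ES^4\le3k^2$, the Paley–Zygmund inequality gives $\mathbb P[S^2\ge k/4]\ge3/16$. By symmetry, each phase is lucky with probability at least $3/32$, conditional on the past.

Call a committee *captured* if at least $\sqrt k/4$ of its members are ever corrupted. In every execution, the number of captured committees is at most

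$$
\frac{4t}{\sqrt k}\le\sqrt{\frac{32\,t^2m}{n}}\le\frac m{32}.
$$

Each corrupted member shifts a received sum by at most $2$. So in a lucky phase whose committee is not captured, every honest player's received sum has sign $b$. All honest players then end the phase holding $b$, and they decide by the end of the next phase.

Group the phases into sweeps of $m$, one for each committee. Conditional on the past, a sweep contains at least $3m/32$ lucky phases in expectation, and never more than $m$. It therefore contains more than $m/32$ lucky phases with probability at least $2/31$. In that event, some lucky phase has a committee that is not captured.

The expected number of sweeps until this happens is at most $16$. So all honest players decide within $3(16m+1)=O(1+t^2/n)$ rounds in expectation. $\blacksquare$

### A.6 Proof of Proposition 3

Pad the protocol to a fixed length with deterministic messages. Apply Lemma 3 with the speaker as the owner and the honest distribution of the next message as the raw distribution. As the target, take the distribution of the next message conditional on the transcript ending in the given set.

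The published transcript then lies in that set with certainty. By the chain rule, $\sum_i\kappa_i$ is the divergence of the conditioned transcript distribution from the honest one, which equals $\ln(1/\beta)$. The adversary corrupts exactly the touched players. Their expected number is at most

$$
\sum_i\sqrt{2\kappa_i}\le\sqrt{2n\ln(1/\beta)}.\qquad\blacksquare
$$
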